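\documentclass[10pt,reqno,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\Dsg}{\mathcal{D}_{\mathrm{sg}}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cot}{}
\renewcommand{\cot}{\mathbin{\widehat{\otimes}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\stabHom}{\underline{Hom}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Har}{Har}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tw}{Tw}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
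\newtheorem{cor}[equation]{Corollary}
\newtheorem{ass}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\title{Singularity categories of noncommutative deformations of normal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be the coordinate ring of a normal affine surface in characteristic $0$, with arbitrary singularities. We show that every formal deformation of $R$ as an associative algebra determines a commutative deformation of $R$, and that the two deformations have equivalent singularity categories. The same is true for local complete intersections with isolated singularities in every higher dimension, but it fails for Gorenstein threefolds. We deduce that a surface singularity which cannot be smoothed cannot be smoothed noncommutatively either. We also obtain the corresponding result for filtered algebras, and use it to describe the singularities of noncommutative del Pezzo surfaces with very general quantum parameter.
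\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
We work over an algebraically closed field $\Bbbk$ of characteristic $0$. The singularity category of a noetherian ring $C$, which goes back to Buchweitz \cite{Bu}, is the triangulated category
\[
\Dsg(C) = \mathcal{D}^{\mathrm b}(C\text{-mod})/\mathrm{Perf}(C).
\]
Its definition makes no use of points or of a centre, so it allows us to compare the singularities of a noncommutative ring with those of a variety.

In \cite{Cr}, Crawford raised the question of when a noncommutative ring $C$, and in particular a noncommutative surface, admits commutative rings $R_1,\dots,R_s$ with $\Dsg(C) \simeq \bigoplus_i \Dsg(R_i)$. He showed that this is the case for the deformations $\mathcal{O}^\lambda$ of Kleinian singularities constructed by Crawley-Boevey and Holland \cite{CBH}, and a second proof was given by Kalck and Yang \cite[\S 9]{KY}. Both proofs rest on the deformed preprojective algebra, and hence on the McKay correspondence. Other results in this direction also concern particular families, such as quantum Kleinian singularities \cite{Cr2} and noncommutative quadrics \cite{RSS2}.

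There is reason to expect a general statement. A first order deformation of a commutative algebra is the sum of a commutative deformation and a skew-symmetric biderivation. Barmeier and Wang \cite{BW} observed that, for an isolated hypersurface singularity, the second summand vanishes in singular Hochschild cohomology. They conjectured that ``purely noncommutative'' deformations of isolated singularities do not change the singularity category, and they studied the surface singularities $\frac1k(1,1)$ from this point of view.

In this paper we answer Crawford's question for all deformations of all normal affine surfaces. The surface need not be Gorenstein, rational or quasi-homogeneous. Below, deformations are flat, complete and associative (see Definition \ref{defdef}), and $\mathcal{T}^\natural$ denotes the idempotent completion of $\mathcal{T}$.

\begin{thm}[Theorem \ref{model}, Theorem \ref{equiv}, Corollary \ref{generic}] \label{intromain}
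Let $R$ be the coordinate ring of a normal affine surface, or of an affine variety of dimension at least $3$ which is a local complete intersection with isolated singularities. Let $A$ be a deformation of $R$ over $\Lambda = \Bbbk[[t_1,\dots,t_r]]$, and let $K$ be the field of fractions of $\Lambda$. Then $A$ determines, up to equivalence, a commutative deformation $A^{\mathrm c}$ of $R$ over $\Lambda$, and there are triangle equivalences
\[
\Dsg(A) \simeq \Dsg(A^{\mathrm c}) \quad\text{and}\quad \Dsg(A\otimes_\Lambda K) \simeq \Dsg(A^{\mathrm c}\otimes_\Lambda K).
\]
If $r=1$, then $A^{\mathrm c}\otimes_\Lambda K$ has finitely many singular points. Their complete local rings $R_1,\dots,R_s$ are normal of the same dimension as $R$, and
\[
\Dsg(A\otimes_\Lambda K)^\natural \simeq \bigoplus_{i=1}^s \Dsg(R_i)^\natural.
\]
\end{thm}

We call $A^{\mathrm c}$ the \emph{commutative model} of $A$. The assignment $A \mapsto A^{\mathrm c}$ fixes commutative deformations, and to first order it discards the skew-symmetric part (Proposition \ref{firstorder}). It is therefore natural to call $A$ purely noncommutative when $A^{\mathrm c}$ is the trivial deformation. With this definition, Theorem \ref{intromain} proves the conjecture of Barmeier and Wang for normal surfaces and for isolated complete intersection singularities.

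The theorem also shows that noncommutativity is of no help in removing a surface singularity.

\begin{cor} \label{introsmooth}
Let $R$ be as in Theorem \ref{intromain}. If $R$ has a deformation over $\Bbbk[[t]]$ whose generic fibre has finite global dimension, then it has a commutative deformation over $\Bbbk[[t]]$ whose generic fibre is regular.
\end{cor}

For example, the cone over an elliptic curve of degree at least $10$ has no smoothing \cite{Pi}, so all of its noncommutative deformations are singular. In contrast, the fourfold $\Bbbk^4/\{\pm1\}$ is rigid \cite{Sc}, while the ring of invariants of the second Weyl algebra under $\pm 1$ has finite global dimension.

Our methods apply to finitely generated algebras as well as to formal deformations. Many noncommutative surfaces are filtered algebras whose associated graded ring is itself noncommutative, and the second part of the next result is designed for these.

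\begin{thm}[Theorem \ref{filtered}, Theorem \ref{families}] \label{introfiltered}
Let $R$ be as in Theorem \ref{intromain}, and suppose that it is connected graded. Let $U$ be a filtered algebra such that either
\begin{enumerate}
\item $\gr U \cong R$; or
\item $\Bbbk = \CC$, and $\gr U$ is a very general member of a flat one-parameter family of graded algebras which contains $R$.
\end{enumerate}
Then $\Dsg(U) \simeq \Dsg(S)$ for a finitely generated commutative algebra $S$ which is normal, has isolated singularities, and has the same dimension as $R$.
\end{thm}

The algebras $\mathcal{O}^\lambda$ are a special case of (1). Part (2) applies when $\gr U$ is the twisted homogeneous coordinate ring $\Tw(E,\mathcal{L},\tau)$ of an elliptic curve. Such algebras $U$ include the affine noncommutative del Pezzo surfaces of \cite{EG} and the affine parts of the elliptic algebras of \cite{RSS1}.

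\begin{cor} \label{introelliptic}
Let $\mathcal{L}$ be an ample line bundle on a complex elliptic curve $E$. For all but countably many translations $\tau$ of $E$, the following holds. If $U$ is any filtered algebra with $\gr U \cong \Tw(E,\mathcal{L},\tau)$, then $\Dsg(U)^\natural$ is either a finite direct sum of singularity categories of Kleinian singularities, or the singularity category of one complete simple elliptic singularity.
\end{cor}

Our argument gives no information about the excluded translations. Finally, we show that the complete intersection hypothesis cannot be weakened to the Gorenstein property, even for a rigid quotient singularity of dimension $3$.

\begin{thm}[Theorem \ref{counter}]
The threefold singularity $\frac13(1,1,1)$ has a deformation $A$ over $\Bbbk[[t]]$ such that $\Dsg(A\otimes_\Lambda K)^\natural$ is not equivalent, as a $K$-linear triangulated category, to $\Dsg(S)^\natural$ for any commutative noetherian $K$-algebra $S$.
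\end{thm}

We now describe the proof of Theorem \ref{intromain} for surfaces. If $A$ is noncommutative and $B$ is commutative, then the bimodule $R$ never deforms to an $(A,B)$-bimodule. We deform the ideal $I \subset R\otimes R$ of the diagonal instead. A depth argument shows that $\Ext^2_{R\otimes R}(I,I)$ is exactly the space of first order commutative deformations of $R$. As a result, every obstruction to deforming $I$ can be cancelled by adjusting $B$, and this determines $B = A^{\mathrm c}$ along with a bimodule $M$. Tensoring with $I$ is the syzygy functor, which is invertible on $\Dsg(R)$. It does not follow formally that $M$ is invertible, since the morphism spaces of $\Dsg(R)$ are not finitely generated when $R$ is not Gorenstein. We construct an inverse by deforming a second bimodule, built from the local cohomology of $R$ at its singular points.

One should think of $\Spec A^{\mathrm c}$ as a Hilbert scheme of one point on $A$, with universal ideal $M$. This picture is suggested by the work of Rains on smooth projective noncommutative rational surfaces. For those surfaces, the orthogonal complement of the structure sheaf does not depend on the quantum parameter \cite{Ra1}, and the Hilbert scheme of one point is the corresponding commutative surface \cite[\S 17.3]{Ra2}. The equivalences that we construct are a completed form of Wang's singular equivalences of Morita type with level \cite{Wa}. We also use the familiar device of comparing two deformation problems through a triangular matrix algebra; see \cite{Pa} for a recent application to stable equivalences.

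\subsection{Organisation of the paper}
Section \ref{prelim} collects the facts that we need about modules over a deformation. The commutative model is constructed in Section \ref{modelsec}, and the proof of Theorem \ref{intromain} is completed in Section \ref{equivsec}. Section \ref{filteredsec} treats filtered algebras. The three-dimensional counterexample is given in the appendix.

\section{Preliminaries} \label{prelim}

\subsection{Conventions}
Modules are left modules unless we say otherwise, and unadorned tensor products are over $\Bbbk$. We write $R^e = R\otimes R$, $\Lambda = \Bbbk[[t_1,\dots,t_r]]$ and $\m = (t_1,\dots,t_r)$. The symbol $\cot$ denotes an $\m$-adically completed tensor product, and $\Omega X$ denotes a syzygy of $X$. The following is in force everywhere except in the appendix.

\begin{ass} \label{assumption}
$R$ is a finitely generated commutative $\Bbbk$-algebra which is a domain of dimension $d$, and either
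\begin{enumerate}
\item[(a)] $d=2$ and $R$ is normal; or
\item[(b)] $d\geqslant 3$ and $R$ is a local complete intersection with isolated singularities.
\end{enumerate}
\end{ass}

In both cases $R$ is normal and Cohen-Macaulay, and its singular locus $Z$ is finite.

Our results up to and including Theorem \ref{equiv} also hold, with the same proofs, in the following \emph{graded setting}. The algebra $R$ is connected graded, and each $t_i$ has degree $0$ or $1$. All modules are graded, morphisms have degree $0$, $\Hom$ means the direct sum of the spaces of homogeneous maps, and completions are taken in each degree separately. Thus $\Lambda$ becomes a polynomial ring in the variables of degree $1$ over the power series ring in the variables of degree $0$, and $\Dsg$ becomes the graded singularity category.

\subsection{Definitions and basic results}
A $\Lambda$-module is \emph{topologically free} if it is isomorphic to $V\cot\Lambda$ for a vector space $V$. The \emph{reduction} of a $\Lambda$-module $X$ is $X_0 = X/\m X$.

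\begin{defn} \label{defdef}
A \emph{deformation} of a $\Bbbk$-algebra $C_0$ is a topologically free associative $\Lambda$-algebra $C$, together with an identification of its reduction with $C_0$. Two deformations are \emph{equivalent} if there is an isomorphism of $\Lambda$-algebras between them which reduces to the identity. A \emph{$C$-lattice} is a $C$-module which is topologically free over $\Lambda$.
\end{defn}

Lattices are not assumed to be finitely generated. If $A$ and $B$ are deformations of $R$, then an \emph{$(A,B)$-lattice} is a lattice over $A\cot_\Lambda B^{\mathrm{op}}$, which is a deformation of $R^e$. For the rest of this section, $C$ is a deformation of $R$ or of $R^e$.

\begin{lem} \label{nakayama} \leavevmode
\begin{enumerate}
\item A map of lattices is surjective, or bijective, if and only if its reduction is. The kernel of a surjection is a lattice. Thus the $C$-lattices form an exact category, on which reduction is exact.
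\item This category has enough projectives, and a lattice $P$ is projective in it if and only if $P_0$ is a projective $C_0$-module. Consequently, a lattice has finite projective dimension in this category if and only if its reduction has finite projective dimension.
\item The ring $C$ is noetherian, and an $r$th syzygy of a finitely generated $C$-module is a lattice.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that the reduction of $f : X\to Y$ is surjective. By completeness, $f$ has a $\Lambda$-linear section. A basis of $\ker f_0$ therefore lifts to $\ker f$, and any such lift is a topological basis of $\ker f$.

(2) The \emph{free} lattices $C\cot V$ are projective, and every lattice is a quotient of one. Hence projective lattices have projective reduction. Conversely, if $P_0$ is projective then $P_0\oplus (C_0\otimes V)$ is free for some $V$. Lifting a basis and using (1), we see that $P\oplus (C\cot V)$ is a free lattice.

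(3) The $\m$-adic associated graded ring of $C$ is $C_0[t_1,\dots,t_r]$. Hence $C$ is noetherian, its finitely generated modules are complete, and the $t_i$ form a regular sequence on it. An $r$th syzygy $X$ then satisfies $\Tor_1^\Lambda(\Bbbk,X) = 0$. It follows that each $X/\m^\nu X$ is free over $\Lambda/\m^\nu$, and so $X$ is topologically free.
\end{proof}

From now on, projectivity of a lattice refers to this exact category. Let $M$ be an $(A,B)$-lattice which is projective on each side. Then $M\cot_B -$ and $\Hom_A(M,-)$ take lattices to lattices, are exact, and commute with reduction, as one sees by reducing to the case where $M$ is free on the relevant side. By Lemma \ref{nakayama} (2), the functor $M\cot_B-$ also preserves projectives.

Write $\stabHom$ for morphisms modulo those which factor through a projective lattice. Two lattices are \emph{stably isomorphic} if they become isomorphic in the resulting stable category, or equivalently after adding projective summands. Let $\Sg(C)$ be the quotient of the bounded derived category of $C$-lattices by the bounded complexes of projective lattices. Taking $r=0$ defines $\Sg(C_0)$, using all $C_0$-modules. By a theorem of Keller and Vossieck \cite{KV}, valid in any exact category with enough projectives, every object of $\Sg(C)$ is a shift of a lattice, $\Omega X\cong X[-1]$, and
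\begin{equation} \label{KVformula}
\Hom_{\Sg(C)}(X,Y) = \varinjlim_j \stabHom(\Omega^jX,\Omega^jY)
\end{equation}
for lattices $X$ and $Y$. In particular, $X \cong Y$ in $\Sg(C)$ if and only if $\Omega^jX$ and $\Omega^jY$ are stably isomorphic for $j\gg0$. The category $\Dsg(C)$ has the same description in terms of finitely generated modules.

\begin{lem} \label{big} \leavevmode
\begin{enumerate}
\item $\Dsg(C)$ is equivalent to the full triangulated subcategory of $\Sg(C)$ formed by the shifts of finitely generated lattices.
\item A map of lattices is invertible in $\Sg(C)$ if its reduction is invertible in $\Sg(C_0)$.
\item If $X$ is a lattice and $X_0$ is stably isomorphic to a finitely generated module, then $X$ is stably isomorphic to a finitely generated lattice.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma \ref{nakayama} (3), finitely generated lattices and finitely generated modules have the same bounded derived category, which gives a triangle functor $\Dsg(C)\to\Sg(C)$. If a map into a finitely generated lattice $Y$ factors through a projective lattice, then it factors through any surjection $C^a\to Y$. The functor is therefore fully faithful by \eqref{KVformula}.

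(2) Add a free lattice to the source to make the map surjective. The reduction of the kernel has finite projective dimension, and hence so does the kernel.

(3) After adding a free lattice to $X$, we may assume that $X_0$ is the direct sum of a finitely generated module and a free module. It then has a presentation with finitely many relations. By Lemma \ref{nakayama} (1), this lifts to a presentation
\[
C^b \xrightarrow{\ \rho\ } \widehat{\bigoplus}_{i\in\Theta}\, C \longrightarrow X \longrightarrow 0.
\]
The components $\rho_i\in\Hom_C(C^b,C)$ tend to zero $\m$-adically. Since $C$ is noetherian, the right $C$-module that they generate is generated by the $\rho_j$ with $j$ in some finite subset $\Theta'$. The ideal $\m C$ is generated by central elements, so the Artin-Rees lemma applies. It allows us to write $\rho_i = \sum_{j\in\Theta'}\rho_jc_{ji}$ for $i\notin\Theta'$, where $c_{ji}\to0$ for each $j$. There is then an automorphism of the middle term which fixes the coordinates $x_j$ for $j\in\Theta'$ and replaces each other coordinate $x_i$ by $x_i-\sum_j x_jc_{ji}$. This automorphism carries the image of $\rho$ into $C^{\Theta'}$. Hence $X$ is the direct sum of a finitely generated lattice and a free lattice.
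\end{proof}

\begin{lem} \label{localise}
Let $A$ and $B$ be deformations of $R$, and let $\Sigma\subset\Lambda$ be a multiplicative set. Then a $\Lambda$-linear triangle equivalence $\Dsg(B)\simeq\Dsg(A)$ induces a triangle equivalence $\Dsg(\Sigma^{-1}B)\simeq\Dsg(\Sigma^{-1}A)$. In the graded setting, we assume that $\Sigma$ is homogeneous and that the equivalence commutes with the degree shift.
\end{lem}
\begin{proof}
Every finitely generated $\Sigma^{-1}A$-module is the localisation of a finitely generated $A$-module, and $\stabHom$ between finitely generated modules commutes with central localisation. By \eqref{KVformula}, the category $\Dsg(\Sigma^{-1}A)$ is obtained from $\Dsg(A)$ by localising its morphism modules at $\Sigma$. Up to isomorphism, each of its morphisms comes from $\Dsg(A)$, and hence so does each of its triangles. The same holds for $B$.
\end{proof}

\section{The commutative model of a deformation} \label{modelsec}

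\subsection{Extensions of a syzygy of the diagonal}
Let $I$ be the kernel of the multiplication $R\otimes R\to R$. Write $I^{(j)}$ for its $j$th tensor power over $R$ as a bimodule, with $I^{(0)} = R$. These bimodules are free on each side, and there are exact sequences
\begin{equation} \label{syz}
0\to I^{(j+1)}\to I^{(j)}\otimes R\to I^{(j)}\to0
\end{equation}
whose middle terms are free bimodules. Splicing these gives a free resolution of $R$ over $R^e$. If $F_j$ denotes the part of this resolution in homological degrees $0,\dots,j-1$, then we have a triangle
\begin{equation} \label{triangle}
F_j\to R\xrightarrow{\ c_j\ } I^{(j)}[j]\to F_j[1].
\end{equation}
For a deformation $A$ we define $I_A^{(j)}$ in the same way, using completed tensor products. It is a $j$th syzygy of the $(A,A)$-lattice $A$, its reduction is $I^{(j)}$, and $I_A^{(j)}\cot_A-$ induces the functor $[-j]$ on $\Sg(A)$.

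Set $n=1$ in case (a) of Assumption \ref{assumption}, and $n=d$ in case (b). The bimodule that we shall deform is
\[
W = I^{(n)}.
\]
Let $\chi^i : \HH^i(R)\to\Ext^i_{R^e}(W,W)$ be the map $\xi\mapsto W\otimes_R\xi$. For $i\geqslant1$, composition with $c_n$ identifies $\Ext^i_{R^e}(W,W)$ with $\Ext_{R^e}^{i+n}(R,W)$, and $\chi^i(\xi)\circ c_n = \pm\, c_n\circ\xi$. Applying $\RHom_{R^e}(R,-)$ to \eqref{triangle} therefore gives exact sequences
\begin{equation} \label{les}
\Ext^i_{R^e}(R,F_n)\xrightarrow{\mu^i}\HH^i(R)\xrightarrow{\chi^i}\Ext^i_{R^e}(W,W)\to\Ext^{i+1}_{R^e}(R,F_n)\xrightarrow{\mu^{i+1}}\HH^{i+1}(R)
\end{equation}
for all $i\geqslant1$. Since $R$ is finitely generated over the noetherian ring $R^e$, these groups are the same in the graded and ungraded settings. We may thus ignore gradings in this subsection.

We recall some facts which rely on the characteristic being $0$; see \cite{Ba}, \cite[\S 8]{Qu} and \cite[\S 4.5]{Lo}. The shuffles span a subcomplex $\mathsf{Sh}$ of the Hochschild chain complex of $R$. It lies in homological degrees $\geqslant2$ and is a direct summand as a complex of $R$-modules. Dually, the Hochschild cochain complex is the direct sum of $\mathsf{C} = \Hom_R(\mathsf{Sh},R)$ and the Harrison complex, which consists of the cochains that vanish on shuffles. The Harrison cohomology $\Har^i(R)$ is supported on $Z$ for $i\geqslant2$, and
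\[
\Har^1(R) = \HH^1(R), \qquad \HH^2(R)/\Har^2(R) = \Hom_R(\Omega^2_{R/\Bbbk},R).
\]
Finally, $\HH_j(R) = \bigoplus_{p\leqslant j} H_{j-p}(\wedge^p\mathbb{L})$, where $\wedge^p \mathbb{L}$ is a derived exterior power of the cotangent complex.

\begin{lem} \label{depth}
The map $\Ext^i_{R^e}(R,F_n)\to\HH^i(R)/\Har^i(R)$ induced by $\mu^i$ is bijective for $i=2$ and injective for $i=3$.
\end{lem}
\begin{proof}
Consider case (a), where $F_n = R^e$. Put $D = \RHom_{R^e}(R,R^e)$, and let $Q$ be the cone of the composite
\[
D\to\RHom_{R^e}(R,R)\to\mathsf{C}
\]
in the derived category of $R^e$. It suffices to show that $H^i(Q) = 0$ for $i\leqslant2$.

Near a smooth point of $\Spec R$, the diagonal is cut out by a regular sequence of length two. The Koszul complex shows that, near such a point, $D$ has cohomology only in degree $2$, the map $H^2(D)\to\HH^2(R)$ is an isomorphism, and $\HH^i(R) = 0$ for $i>2$. The cohomology of $Q$ is therefore supported on the finite set $Z$, embedded diagonally in $\Spec R^e$. Hence $Q\simeq\mathrm{R}\Gamma_Z Q$.

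Now $D$ is represented by a complex of finitely generated free $R^e$-modules in degrees $\geqslant0$, and $R^e$ is Cohen-Macaulay of dimension $4$. Thus $\mathrm{R}\Gamma_ZD$ has no cohomology below degree $4$. The complex $\mathsf{Sh}$ consists of projective $R$-modules and has finitely generated homology, so $\mathsf{C}$ is homotopy equivalent to a complex of finitely generated projective $R$-modules in degrees $\geqslant2$. As $R$ is Cohen-Macaulay of dimension $2$, the complex $\mathrm{R}\Gamma_Z\mathsf{C}$ has no cohomology below degree $4$ either. It follows that $Q$ has none below degree $3$.

Now consider case (b). Here $R$ and $R^e$ are Gorenstein, so $\RHom_{R^e}(R,R^e)\simeq L[-d]$ for an invertible $R$-module $L$. Since $F_d$ is a bounded complex of free bimodules, $\RHom_{R^e}(R,F_d)\simeq L\otimes_{R^e}F_d[-d]$. Therefore
\[
\Ext^i_{R^e}(R,F_d)\cong L\otimes_R\HH_{d-i}(R) \qquad\text{for } i\geqslant2.
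\]
Locally, $\wedge^p\mathbb{L}$ is a complex of finitely generated free modules of length at most $p$, and its higher homology is supported on $Z$. For $p<d$, the acyclicity lemma \cite[Lemme 1.8]{PS} shows that it is a resolution of $\Omega^p_{R/\Bbbk}$. So for $j<d$, the module $\HH_j(R) = \Omega^j_{R/\Bbbk}$ is locally free away from $Z$ and has depth at least $d-j$ at each point of $Z$. In particular, $\Ext^2_{R^e}(R,F_d)$ is reflexive and $\Ext^3_{R^e}(R,F_d)$ is torsion-free.

For $i\geqslant1$ the module $\Ext^{i+d}_{R^e}(R,W)$ vanishes away from $Z$. By \eqref{les}, the two maps in the statement are isomorphisms away from $Z$. The first is a map between reflexive modules over a normal domain, so it is bijective. The second has torsion-free source, so it is injective.
\end{proof}

\begin{prop} \label{chi}
The restriction of $\chi^i$ to $\Har^i(R)$ is surjective for $i=1$, bijective for $i=2$, and injective for $i=3$.
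\end{prop}
\begin{proof}
By Lemma \ref{depth}, $\mu^2$ and $\mu^3$ are injective, so $\chi^1$ and $\chi^2$ are surjective by \eqref{les}. The same lemma shows that $\ker\chi^2 = \operatorname{im}\mu^2$ is a complement to $\Har^2(R)$, and that $\ker\chi^3 = \operatorname{im}\mu^3$ meets $\Har^3(R)$ in zero.
\end{proof}

\subsection{Construction of the model}

\begin{thm} \label{model}
Let $A$ be a deformation of $R$. Then there exist a commutative deformation $B$ of $R$ and an $(A,B)$-lattice $M$ with $M_0 = W$. The pair $(B,M)$ is unique up to an isomorphism which reduces to the identity.
\end{thm}
\begin{proof}
Let $T = \left(\begin{smallmatrix}R&W\\0&R\end{smallmatrix}\right)$. We seek an associative product on $T\cot\Lambda$ which deforms that of $T$, respects the matrix decomposition, agrees with the product of $A$ in the upper left corner, and is commutative in the lower right corner. Units may be ignored. Indeed, an associative deformation of a unital algebra is unital, and the units of $A$ and $B$ act on $M$ as idempotents which reduce to the identity, and hence as the identity.

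An $i$-cochain in the Hochschild complex of $T$ relative to $\Bbbk\times\Bbbk$ is a triple $(\alpha,\beta,\gamma)$ with
\[
\alpha,\beta : R^{\otimes i}\to R, \qquad \gamma : \bigoplus_{p+q=i-1}R^{\otimes p}\otimes W\otimes R^{\otimes q}\to W.
\]
Let $\mathsf{G}$ be the subcomplex of triples in which $\alpha = 0$ and $\beta$ is a Harrison cochain. The triples $(0,0,\gamma)$ form a subcomplex of $\mathsf{G}$, which computes $\Ext^{i-1}_{R^e}(W,W)$ by means of the two-sided bar resolution of $W$. The quotient is the Harrison complex. If $\beta$ is a cocycle, then the only nonzero component of the coboundary of $(0,\beta,0)$ is
\[
w\otimes b_1\otimes\dots\otimes b_i\mapsto w\,\beta(b_1,\dots,b_i),
\]
which represents $\pm\chi^i(\beta)$. We therefore have exact sequences
\[
\Har^{i-1}(R)\xrightarrow{\chi^{i-1}}\Ext^{i-1}_{R^e}(W,W)\to H^i(\mathsf{G})\to\Har^i(R)\xrightarrow{\chi^i}\Ext^i_{R^e}(W,W).
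\]
By Proposition \ref{chi}, $H^2(\mathsf{G}) = H^3(\mathsf{G}) = 0$.

Suppose that a product of the required kind has been found modulo $\m^\nu$, where $\nu\geqslant1$. Lift it to a bilinear product modulo $\m^{\nu+1}$, using the product of $A$ in the upper left corner, a commutative lift in the lower right corner, and arbitrary lifts of the two actions. The associator of this lift is a Hochschild $3$-cocycle with coefficients in $\m^\nu/\m^{\nu+1}$. Its first component is zero, since $A$ is associative. Its second component is the associator of a commutative product, and so it vanishes on shuffles. It is thus a cocycle of $\mathsf{G}\otimes\m^\nu/\m^{\nu+1}$, and hence the coboundary of a $2$-cochain of this complex. Correcting the lift by this $2$-cochain makes it associative. The correction does not alter $A$, and it preserves commutativity in the lower right corner because Harrison $2$-cochains are symmetric. Passing to the limit proves existence.

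If two solutions agree modulo $\m^\nu$, then their difference modulo $\m^{\nu+1}$ is a $2$-cocycle of $\mathsf{G}\otimes\m^\nu/\m^{\nu+1}$. It is the coboundary of a $1$-cochain $(0,\beta,\gamma)$. Transporting one solution along the maps $1+\beta$ and $1+\gamma$ makes the two agree modulo $\m^{\nu+1}$. These maps are congruent to the identity modulo $\m^\nu$, so their infinite composite converges, which proves uniqueness.
\end{proof}

\begin{defn}
The deformation $B$ of Theorem \ref{model} is the \emph{commutative model} of $A$, written $A^{\mathrm c}$.
\end{defn}

\begin{prop} \label{firstorder}
If $A$ is commutative, then $A^{\mathrm c}$ is equivalent to $A$. In general, the class of $A^{\mathrm c}$ in $\HH^2(R)\otimes\m/\m^2$ is the symmetric part of the class of $A$.
\end{prop}
\begin{proof}
For the first claim, take $M = I_A^{(n)}$ and use uniqueness. For the second, let $\alpha$ and $\beta$ be the first order cocycles of $A$ and $A^{\mathrm c}$. The triples $(A,A,I_A^{(n)})$ and $(A,A^{\mathrm c},M)$ both give deformations of $T$. The difference of their first order terms is a cocycle of the form $(0,\alpha-\beta,\gamma)$, and so $\chi^2(\alpha-\beta) = 0$.

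It remains to show that $\ker\chi^2 = \operatorname{im}\mu^2$ consists of skew-symmetric classes. The image of $\mu^2$ does not depend on which free resolution of $R$ is truncated to define $F_n$, so we may use the bar resolution. Reversing the order of the tensor factors, with suitable signs, preserves this resolution and its truncations while exchanging the two actions of $R$. Hence $\operatorname{im}\mu^2$ is stable under the involution of $\HH^2(R)$ which exchanges the arguments of a cocycle. By Lemma \ref{depth} it is a complement to the $(+1)$-eigenspace $\Har^2(R)$, so it is the $(-1)$-eigenspace.
\end{proof}

\section{The singularity category of a deformation} \label{equivsec}

We now show that the bimodule $M$ of Theorem \ref{model} induces an equivalence. The inverse will be produced by the following lifting lemma.

\begin{lem} \label{lift}
Let $C$ be a deformation of $C_0$, let $J$ be a $C$-lattice, and let $\psi_0 : N_0\to J_0$ be a map of $C_0$-modules. Suppose that the induced map
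\[
\Ext^i_{C_0}(N_0,N_0)\to\Ext^i_{C_0}(N_0,J_0)
\]
is surjective for $i=1$ and injective for $i=2$. Then $\psi_0$ is the reduction of a map of $C$-lattices $\psi : N\to J$.
\end{lem}
\begin{proof}
Suppose that the action on $N_0\cot\Lambda$ and the map $\psi$ have been constructed modulo $\m^\nu$. Lift both $\Lambda$-linearly modulo $\m^{\nu+1}$, and set
\[
o(a,b,x) = a(bx)-(ab)x, \qquad e(a,x) = a\psi(x)-\psi(ax).
\]
These are cochains, with coefficients in $\m^\nu/\m^{\nu+1}$, in the bar complexes which compute $\Ext_{C_0}(N_0,N_0)$ and $\Ext_{C_0}(N_0,J_0)$. They satisfy $\partial o = 0$ and $\partial e = -\psi_0\circ o$. By the injectivity hypothesis, $o$ is a coboundary, so we may correct the action to make $o = 0$. Then $e$ is a cocycle, and by the surjectivity hypothesis $e = \psi_0\circ u-\partial v$ for a $1$-cocycle $u$ and a $0$-cochain $v$. Adding $u$ to the action and $v$ to $\psi$ keeps $o = 0$ and makes $e = 0$. Now pass to the limit. As before, the action is automatically unital.
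\end{proof}

\begin{prop} \label{inverse}
Let $A$ and $B$ be deformations of $R$, and let $M$ be an $(A,B)$-lattice with $M_0 = I^{(d)}$. Then there exist an integer $\ell\geqslant0$ and a $(B,A)$-lattice $N'$ such that $N'_0$ is stably isomorphic to $I^{(\ell)}$, and $M\cot_BN'$ is stably isomorphic to $I_A^{(\ell+d)}$ as an $(A,A)$-lattice.
\end{prop}
\begin{proof}
\emph{Step 1: a bimodule supported at the singular points.} Let $f_1,\dots,f_a$ generate the ideal of $Z$. Since $R$ is Cohen-Macaulay and $Z$ is finite, the only cohomology of the \v{C}ech complex
\[
R\to\bigoplus_i R_{f_i}\to\dots\to R_{f_1\cdots f_a}
\]
is $H = H^d_Z(R)$, in degree $d$. We thus have a morphism $H\to R[d]$ whose cone is a finite complex of direct sums of modules $R_f$, where $f$ vanishes on $Z$. Each $R_f$ has projective dimension at most $1$ over $R$, so $H$ has finite projective dimension. Choose $m\geqslant d$ which is at least this dimension.

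Regard these $R$-modules as bimodules with equal left and right actions, and put
\[
Y = I_A^{(m)}, \qquad N_0 = H\otimes_RY_0.
\]
Tensoring $H\to R[d]$ with $Y_0 = I^{(m)}$ gives a morphism $\varepsilon : N_0\to Y_0[d]$ in the derived category of $R^e$. Its cone is a finite complex of direct sums of the bimodules $R_f\otimes_RY_0$. We record three properties.
\begin{enumerate}
\item[(i)] $N_0$ is projective as a right $R$-module. Indeed, by \eqref{syz} it is an $m$th syzygy of the right module $H$.
\item[(ii)] $\varepsilon$ is invertible in $\Sg(R^e)$. To see this, note that $R_f$ is a module over the regular ring $R_f\otimes R_f$, which is obtained from $R^e$ by inverting one element. So $R_f$ has finite projective dimension over $R^e$. Applying $R_f\otimes_R-$ to \eqref{syz} gives exact sequences whose middle terms are free over $R_f\otimes R$. Hence $R_f\otimes_RY_0$ also has finite projective dimension over $R^e$.
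\item[(iii)] Composition with $\varepsilon$ is a bijection $\Ext^i_{R^e}(N_0,N_0)\to\Ext^{i+d}_{R^e}(N_0,Y_0)$ for all $i$. Indeed, $R_f\otimes_RN_0 = 0$, so $\Ext^*_{R^e}(N_0,-)$ vanishes on all $(R_f\otimes R)$-modules.
\end{enumerate}

\emph{Step 2: an evaluation map.} By (i), $F_d\otimes_RN_0$ is a complex of projective bimodules. So the morphism
\[
c = c_d\otimes_RN_0 : N_0\to(M_0\otimes_RN_0)[d]
\]
exhibits $M_0\otimes_RN_0$ as a $d$th syzygy of the bimodule $N_0$. In particular, $c$ is invertible in $\Sg(R^e)$, and composition with $c$ gives a map
\[
\Ext^i_{R^e}(M_0\otimes_RN_0,Y_0)\to\Ext^{i+d}_{R^e}(N_0,Y_0)
\]
which is surjective for $i=0$ and bijective for $i\geqslant1$. Choose a bimodule map $\phi_0 : M_0\otimes_RN_0\to Y_0$ with $\phi_0\circ c = \varepsilon$. By (ii), $\phi_0$ is invertible in $\Sg(R^e)$. For $\xi\in\Ext^i_{R^e}(N_0,N_0)$ we have
\[
\phi_0\circ(M_0\otimes_R\xi)\circ c = \pm\,\phi_0\circ c\circ\xi = \pm\,\varepsilon\circ\xi.
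\]
It now follows from (iii) that the map
\begin{equation} \label{bijection}
\Ext^i_{R^e}(N_0,N_0)\to\Ext^i_{R^e}(M_0\otimes_RN_0,Y_0), \qquad \xi\mapsto\phi_0\circ(M_0\otimes_R\xi),
\end{equation}
is bijective for all $i\geqslant1$.

\emph{Step 3: lifting.} Let $J = \Hom_A(M,Y)$, which is a $(B,A)$-lattice with $J_0 = \Hom_R(M_0,Y_0)$. Let $\psi_0 : N_0\to J_0$ be adjoint to $\phi_0$. The functors $M_0\otimes_R-$ and $\Hom_R(M_0,-)$ are both exact, so their adjunction extends to $\Ext$ groups, and it identifies \eqref{bijection} with the map induced by $\psi_0$. By Lemma \ref{lift}, $\psi_0$ lifts to a map of $(B,A)$-lattices $\psi : N\to J$. Its adjoint
\[
\phi : M\cot_BN\to Y = I_A^{(m)}
\]
reduces to $\phi_0$. By Lemma \ref{big} (2), $\phi$ is invertible in $\Sg(A\cot_\Lambda A^{\mathrm{op}})$.

Let $N'$ be a $j$th syzygy of $N$ as a $(B,A)$-lattice. Since $M\cot_B-$ is exact and preserves projective bimodule lattices, $M\cot_BN'$ is a $j$th syzygy of $M\cot_BN$. For $j\gg0$, it is therefore stably isomorphic to $I_A^{(m+j)}$. Similarly, (ii) shows that $N'_0$ is stably isomorphic to $I^{(m+j-d)}$ for $j\gg0$. We may take $\ell = m+j-d$.
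\end{proof}

\begin{thm} \label{equiv}
Let $A$ and $B$ be deformations of $R$, and let $M$ be an $(A,B)$-lattice with $M_0 = W$. Then $M\cot_B-$ induces a $\Lambda$-linear triangle equivalence $\Dsg(B)\to\Dsg(A)$. In particular, $\Dsg(A^{\mathrm c})\simeq\Dsg(A)$.
\end{thm}
\begin{proof}
Tensoring with a projective bimodule lattice takes every lattice to a projective one. Now let $L$ be any $(A,B)$-lattice whose reduction is stably isomorphic to some $I^{(j)}$. By Lemma \ref{nakayama} (2), $L$ is projective on each side. So $L\cot_B-$ induces a triangle functor $\Sg(B)\to\Sg(A)$, which depends only on the stable isomorphism class of $L$. If $X$ is a finitely generated lattice, then the reduction of $L\cot_BX$ is stably isomorphic to $I^{(j)}\otimes_RX_0$, and hence to a finitely generated $j$th syzygy of $X_0$. By Lemma \ref{big} (1) and (3), the functor restricts to a functor $\Dsg(B)\to\Dsg(A)$.

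Replacing $M$ by $M\cot_BI_B^{(d-n)}$ changes our functor by a shift, so we may assume that $M_0 = I^{(d)}$. The lattice $N'$ of Proposition \ref{inverse} then gives a functor $\Dsg(A)\to\Dsg(B)$ such that $M\cot_BN'\cot_A-$ is a shift. Interchanging left and right in that proposition gives a $(B,A)$-lattice $N''$ of the same kind such that $N''\cot_AM\cot_B-$ is a shift. Thus $M\cot_B-$ has both a right and a left quasi-inverse, and it is an equivalence.
\end{proof}

We now return to the ungraded setting and complete the proof of Theorem \ref{intromain}. We use Orlov's theorem \cite[Theorem 2.10]{Or} that, for an affine noetherian scheme of finite dimension over a field, $\Dsg(-)^\natural$ depends only on the formal completion along the singular locus.

\begin{cor} \label{generic}
Let $A$ be a deformation of $R$ and put $B = A^{\mathrm c}$. Then $\Dsg(A\otimes_\Lambda K)\simeq\Dsg(B\otimes_\Lambda K)$. If $r=1$, then the singular locus of $B\otimes_\Lambda K$ is a finite set of closed points. Their complete local rings $R_1,\dots,R_s$ are normal of dimension $d$, and $\Dsg(A\otimes_\Lambda K)^\natural\simeq\bigoplus_i\Dsg(R_i)^\natural$.
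\end{cor}
\begin{proof}
The first claim follows from Theorem \ref{equiv} and Lemma \ref{localise}. Suppose that $\Lambda = \Bbbk[[t]]$. Since $t$ is a regular element in the Jacobson radical of $B$, the ring $B$ is Cohen-Macaulay and its maximal ideals have height $d+1$.

Let $\mathfrak{p}$ be a singular prime of $B$ with $t\notin\mathfrak{p}$. Every maximal ideal containing $\mathfrak{p}$ is a singular point of $B$, and hence of $B/tB = R$. So $B/(\mathfrak{p}+tB)$ has finite length, and $B/\mathfrak{p}$ is finite over $\Lambda$ by completeness. Thus $\mathfrak{p}$ defines a maximal ideal of $B[t^{-1}]$ of height $d$. Now $B[t^{-1}]$ is an affinoid $K$-algebra, so it is excellent \cite{Ki}. Its singular locus is therefore closed, and hence finite. By excellence again, each $R_i$ is a Cohen-Macaulay isolated singularity of dimension $d\geqslant2$, and so is normal. Orlov's theorem gives the last claim.
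\end{proof}

\begin{proof}[Proof of Corollary \ref{introsmooth}]
If $A\otimes_\Lambda K$ has finite global dimension, then its singularity category is zero. Hence so is that of $A^{\mathrm c}\otimes_\Lambda K$, and this ring is regular.
\end{proof}

\section{Filtered algebras and noncommutative del Pezzo surfaces} \label{filteredsec}

In this section $R$ is connected graded, and we apply the preceding results in the graded setting. Filtrations are exhaustive and indexed by $\mathbb{N}$. For a filtered algebra $U$, the symbol $\Dsg(U)$ denotes the usual, ungraded, singularity category.

\begin{lem} \label{fibres}
Let $B$ be a commutative deformation of $R$ in the graded setting. Then $B$ is a finitely generated flat $\Lambda$-algebra, and its geometric fibres are normal of dimension $d$ with isolated singularities.
\end{lem}
\begin{proof}
Each homogeneous component of $B$ is finitely generated over the degree zero part of $\Lambda$, so the graded Nakayama lemma applies. It shows that $B$ is a finitely generated algebra, and $B$ is free over $\Lambda$. The graded local ring $B$ is Cohen-Macaulay because $R$ is, so its fibres are Cohen-Macaulay of pure dimension $d$. The locus where $B$ is not smooth over $\Lambda$ is defined by a homogeneous ideal $\mathfrak{j}$. Since $B/(\mathfrak{j}+\m B)$ is finite-dimensional, $B/\mathfrak{j}$ is finite over $\Lambda$. Thus each geometric fibre has finitely many singular points, and it is normal by Serre's criterion.
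\end{proof}

\subsection{Filtered deformations of a commutative ring}

\begin{thm} \label{filtered}
Let $U$ be a filtered algebra with $\gr U\cong R$. Then there is a commutative filtered algebra $S$ with $\gr S\cong R$ and a $\Bbbk$-linear triangle equivalence $\Dsg(U)\simeq\Dsg(S)$. The algebra $S$ is normal with isolated singularities.
\end{thm}
\begin{proof}
The Rees algebra $A$ of $U$ is a deformation of $R$ over $\Lambda = \Bbbk[t]$, where $\deg t = 1$. Let $B = A^{\mathrm c}$ and $S = B/(t-1)$, so that $B$ is the Rees algebra of $S$. By Theorem \ref{equiv} and Lemma \ref{localise}, the rings $A[t^{-1}] = U[t^{\pm1}]$ and $B[t^{-1}] = S[t^{\pm1}]$ have equivalent graded singularity categories. Taking degree zero parts identifies these with $\Dsg(U)$ and $\Dsg(S)$. The last claim is Lemma \ref{fibres}.
\end{proof}

\begin{example}
Let $U = \mathcal{O}^\lambda$, so that $R$ is a Kleinian singularity. Then $\Spec S$ is a fibre of the semiuniversal deformation of $\Spec R$. Its singularities are therefore Kleinian, and they correspond to the components of a full subgraph of the Dynkin graph \cite{Sl}. This recovers the decomposition of \cite{Cr} up to direct summands, although it does not identify the subgraph in terms of $\lambda$.
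\end{example}

\begin{example}
Let $\mathfrak{g}$ be a semisimple Lie algebra with quadratic Casimir element $\kappa$, and let $U = U(\mathfrak{g})/(\kappa-\lambda)$ for some $\lambda\in\Bbbk$. Then $R = \gr U$ is a nondegenerate quadric cone. By completing the square, $S$ is either smooth or isomorphic to $R$. Hence $\Dsg(U)$ is either zero or the singularity category of an ordinary double point of dimension $\dim\mathfrak{g}-1$.
\end{example}

\subsection{Noncommutative associated graded rings}

\begin{thm} \label{families}
Let $\Delta$ be a smooth irreducible complex affine curve, and let $\mathcal{G}$ be a graded $\CC[\Delta]$-algebra whose homogeneous components are finitely generated projective $\CC[\Delta]$-modules. Suppose that one fibre of $\mathcal{G}$ is a connected graded algebra satisfying Assumption \ref{assumption}. Then the following holds for all but countably many $p\in\Delta$. For every filtered algebra $U$ with $\gr U\cong\mathcal{G}|_p$, there is a $\CC$-linear triangle equivalence $\Dsg(U)\simeq\Dsg(S)$, where $S$ is a finitely generated commutative $\CC$-algebra which is normal of dimension $d$ with isolated singularities.
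\end{thm}
\begin{proof}
Let $p_0$ be the given point. Choose a countable algebraically closed subfield $\Bbbk\subset\CC$ over which $\Delta$, $\mathcal{G}$ and $p_0$ are defined, and let $R$ be the fibre at $p_0$ over $\Bbbk$. It satisfies Assumption \ref{assumption}. We exclude the countably many $\Bbbk$-points of $\Delta$. Any other point $p$ gives an embedding $\Bbbk(\Delta)\to\CC$. A local parameter $\hbar$ at $p_0$ gives a second embedding, of $\Bbbk(\Delta)$ into the field of Puiseux series $\KK = \bigcup_e\Bbbk((\hbar^{1/e}))$. Both $\CC$ and $\KK$ are algebraically closed and have transcendence degree $2^{\aleph_0}$ over $\Bbbk(\Delta)$, so we may identify them over $\Bbbk(\Delta)$. Then
\[
\mathcal{G}|_p = G\otimes_{\Bbbk[[\hbar]]}\KK,
\]
where $G$ is the deformation of $R$, with $\deg\hbar = 0$, obtained by completing the family at $p_0$.

A chain of graded one-sided ideals of $\mathcal{G}|_p$ specialises, by means of the valuation ring of $\KK$, to a chain of ideals of $R$ with the same Hilbert functions. Hence $\mathcal{G}|_p$ is noetherian, and so is $U$.

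We next realise the Rees algebra of $U$ as a base change of a deformation of $R$. A finite homogeneous presentation of $R$ lifts to one of $G$, with relations $g_i$, say. The Rees algebra of $U$ is then presented over $\KK[t]$ by the same generators and by homogeneous relations of the form $g_i+th_i$. After replacing $\hbar$ by a root of itself, we may assume that the finitely many coefficients of the $h_i$ lie in $\Bbbk((\hbar))$. After rescaling $t$ by a power of $\hbar$, which does not change the isomorphism class of the fibre at $t=1$, we may assume that they lie in $\Bbbk[[\hbar]]$. Let $A$ be the algebra over $\Lambda = \Bbbk[[\hbar]][t]$ with this presentation. Since $A/tA = G$, lifting a homogeneous basis of $G$ gives a surjection of graded $\Lambda$-modules $G[t]\to A$. Comparing dimensions in each degree shows that it becomes bijective over $\KK$. Its source is torsion-free, so it is bijective. Thus $A$ is a deformation of $R$ over $\Lambda$.

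Let $(B,M)$ be given by Theorem \ref{model}. For $e\geqslant1$, put $K_e = \Bbbk((\hbar^{1/e}))$ and
\[
U_e = A/(t-1)\otimes_{\Bbbk[[\hbar]]}K_e, \qquad S_e = B/(t-1)\otimes_{\Bbbk[[\hbar]]}K_e.
\]
Apply Theorem \ref{equiv} to the base change of $(A,B,M)$ to $\Bbbk[[\hbar^{1/e}]][t]$, and invert $\hbar$ and $t$ using Lemma \ref{localise}. This gives equivalences $\Dsg(S_e)\simeq\Dsg(U_e)$. They are compatible with extension of scalars, since they are all induced by $M$. Now $U\cong\varinjlim U_e$, and we set $S = \varinjlim S_e$. Every finitely generated module over $U$ or $S$ is defined over some $K_e$, and $\stabHom$ commutes with field extensions. By \eqref{KVformula}, the categories $\Dsg(U)$ and $\Dsg(S)$ are the direct limits of the $\Dsg(U_e)$ and the $\Dsg(S_e)$, so they are equivalent. Finally, $S$ is a geometric fibre of $B$, and Lemma \ref{fibres} applies.
\end{proof}

Recall that if $\mathcal{L}$ is an ample line bundle on an elliptic curve $E$ and $\tau$ is a translation, then
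\[
\Tw(E,\mathcal{L},\tau) = \bigoplus_{i\geqslant0}H^0\big(E,\mathcal{L}\otimes\tau^*\mathcal{L}\otimes\dots\otimes(\tau^{i-1})^*\mathcal{L}\big),
\]
with product $a\cdot b = a\otimes(\tau^{\deg a})^*b$.

\begin{proof}[Proof of Corollary \ref{introelliptic}]
As $\tau$ ranges over an affine neighbourhood of the origin of $E$, these algebras form a family as in Theorem \ref{families}. The fibre at the origin is the normal two-dimensional ring $\bigoplus_iH^0(E,\mathcal{L}^i)$. In the notation of the previous proof, $\Spec S$ is an open subset of the geometric generic fibre $X$ of the flat projective $\Bbbk[[\hbar]]$-scheme $\Proj B$. The special fibre $\Proj R[t]$ is the projective cone over $(E,\mathcal{L})$, which is a normal Gorenstein surface with ample anticanonical bundle. These properties are open in flat proper families, so $X$ has them too. By \cite[Theorem 2.2]{HW}, such a surface either has only Kleinian singularities or is a cone over an elliptic curve. Now apply Orlov's theorem to $S$, noting that the singularity category of a complete local Gorenstein ring is idempotent complete.
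\end{proof}

\appendix

\section{A deformation of a threefold with no commutative counterpart}

For a field $K$ of characteristic $0$, let $R$ be the third Veronese subring of $K[x,y,z]$, graded so that cubic monomials have degree $1$. This is the singularity $\frac13(1,1,1)$. It is isolated and Gorenstein with canonical module $R(-1)$, and its Hilbert series is
\[
h_R = \frac{1+7u+u^2}{(1-u)^3}.
\]
Given $q\in K\setminus\{0,1\}$, let $\sigma$ be the automorphism of $R$ induced by $(x,y,z)\mapsto(x,y,qz)$. Let $R^\sigma$ be the vector space $R$ with the product $a*b = \sigma^{\deg b}(a)\,b$. When $q = 1+t$, the same formula defines a deformation $A$ over $\Lambda = \Bbbk[[t]]$ of the third Veronese subring of $\Bbbk[x,y,z]$, in the ungraded sense.

\begin{thm} \label{counter}
Let $\mathcal{D}$ be one of the following categories:
\begin{enumerate}
\item $\Dsg(R^\sigma)$, for any $K$ and $q$ as above; or
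\item $\Dsg(A\otimes_\Lambda K)$, where $K = \Bbbk((t))$ and $q = 1+t$.
\end{enumerate}
Then there is no commutative noetherian $K$-algebra $S$ with a $K$-linear triangle equivalence $\mathcal{D}^\natural\simeq\Dsg(S)^\natural$.
\end{thm}

Since $S$ may be a product of rings, this also excludes finite direct sums of singularity categories.

Let $\mathcal{T}$ be the graded singularity category of $R$. Its morphism spaces, which consist of maps of degree zero, are finite-dimensional. By Auslander-Reiten duality it has the Serre functor $\mathbb{S} = (-1)[2]$; see \cite{Au,IT}. Let $s$ be the functor which twists the action of $R$ by $\sigma$. By \cite{Zh}, the categories of graded modules over $R$ and $R^\sigma$ are equivalent, and the degree shift for $R^\sigma$ corresponds to $\Phi = s\circ(1)$. We use this equivalence to regard objects of $\mathcal{T}$ as objects of $\Dsg(R^\sigma)$, and hence, by extension of scalars in case (2), as objects of $\mathcal{D}$.

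\begin{lem} \label{orbit}
The morphism spaces of $\mathcal{D}$ are finite-dimensional over $K$, and for $X,Y\in\mathcal{T}$ we have
\begin{equation} \label{orbitformula}
\Hom_{\mathcal{D}}(X,Y) = \bigoplus_{i\in\ZZ}\Hom_{\mathcal{T}}(X,\Phi^iY).
\end{equation}
\end{lem}
\begin{proof}
In case (1), the formula is the decomposition of a morphism into homogeneous components. If we represent $X$ and $Y$ by maximal Cohen-Macaulay modules, then the summands vanish for $i\ll0$ for reasons of degree. By Serre duality, they also vanish for $i\gg0$. Now let $X$ and $Y$ be any finitely generated $R^\sigma$-modules. Choosing good filtrations gives $\dim\Ext^j(X,Y)\leqslant\dim\Ext^j(\gr X,\gr Y)$. Since $R^\sigma$ has graded injective dimension $3$, it follows that $\Ext^j(X,R^\sigma) = 0$ for $j>3$. Hence $\Hom_{\mathcal{D}}(X,Y[4]) = \Ext^4(X,Y)$, and this is finite-dimensional by the graded case. After taking syzygies, every morphism space of $\mathcal{D}$ has this form.

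In case (2), we use the following consequence of completeness. A complex of topologically free $\Lambda$-modules is the direct sum of a contractible complex and a complex with terms $V^j\cot\Lambda$, where $V^j$ is the $j$th cohomology of its reduction. For finitely generated $A$-lattices $X$ and $Y$, this shows that $\Ext_A^j(X,A) = 0$ for $j>3$ and that $\Ext_A^4(X,Y)$ is finitely generated over $\Lambda$. Finite-dimensionality follows as before.

Let $A'\subset A$ be the corresponding deformation in the graded setting, with $\deg t = 0$. Then $A'\otimes_\Lambda K = R^\sigma$, and $A$ is the $t$-adic completion of $A'$, so it is flat over $A'$. If $X$ and $Y$ are finitely generated graded $A'$-lattices, then $\Ext_{A'}(X,Y)$ is computed by a direct sum, over internal degrees, of complexes of finitely generated free $\Lambda$-modules. The completion of this sum computes $\Ext_A(A\otimes_{A'}X,A\otimes_{A'}Y)$. Since $\Ext^4(X_0,Y_0)$ is finite-dimensional, all but finitely many of the summands are split exact in cohomological degree $4$. The two $\Ext^4$ groups therefore agree. Inverting $t$, we deduce \eqref{orbitformula} from case (1).
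\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $X = R/\mathfrak{p}$, where $\mathfrak{p}$ is the ideal of the line through $(1,1,1)$. Then $X$ is a polynomial ring in one variable of degree $1$, so $\RHom_R(X,R)\simeq X[-2]$. The exact sequence relating absolute and stable cohomology \cite[\S\S 1--3]{AV} thus gives, for each finitely generated graded module $Y$, an exact sequence of graded spaces
\[
\Tor_2^R(X,Y)\to\Hom_R(X,Y)\to\Hom_{\Dsg(R)}(X,Y)\to\Tor_1^R(X,Y).
\]
If $Y$ is generated in degree $0$, then the outer terms vanish in degree $0$. Since $sX = R/\mathfrak{p}'$ for the ideal $\mathfrak{p}'$ of a different line, we obtain
\begin{equation} \label{points}
\End_{\mathcal{T}}(X) = K, \qquad \Hom_{\mathcal{T}}(X,sX) = 0.
\end{equation}
By Lemma \ref{orbit}, $\End_{\mathcal{D}}(X)$ is a finite-dimensional $\ZZ$-graded algebra with degree zero part $K$, so it is local.

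Suppose that $\mathcal{D}^\natural\simeq\Dsg(S)^\natural$, and let $\mathfrak{q}$ be a singular prime of $S$. The $S$-module $\End_{\Dsg(S)}(S/\mathfrak{q})$ is finite-dimensional over $K$. Its localisation at $\mathfrak{q}$ is the endomorphism ring of the residue field in $\Dsg(S_{\mathfrak{q}})$, which is nonzero. Hence $\mathfrak{q}$ is maximal and $S/\mathfrak{q}$ is finite over $K$. Avramov and Veliche \cite{AV} show that a local ring is Gorenstein if this endomorphism ring has finite rank over the residue field. So $S_{\mathfrak{q}}$ is a Gorenstein isolated singularity.

As $\End_{\mathcal{D}}(X)$ is local, it is supported at just one such prime $\mathfrak{q}$. The spaces of morphisms into and out of shifts of $X$ are therefore unchanged by localisation at $\mathfrak{q}$. By Auslander-Reiten duality for $S_{\mathfrak{q}}$, the functor $\Hom_K(\Hom_{\mathcal{D}}(X,-),K)$ is represented by $X[j]$, where $j = \dim S_{\mathfrak{q}}-1$. On the other hand, \eqref{orbitformula} and Serre duality in $\mathcal{T}$ show that $\mathbb{S}X$ represents this functor on the full subcategory of $\mathcal{D}$ formed by the objects of $\mathcal{T}$. By Yoneda's lemma, $\mathbb{S}X\cong X[j]$ in $\mathcal{D}$. Both objects have endomorphism ring $K$ in $\mathcal{T}$, so some homogeneous component $\mathbb{S}X\to\Phi^iX[j]$ of this isomorphism is an isomorphism in $\mathcal{T}$. That is,
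\begin{equation} \label{last}
X\cong s^iX(i+1)[j-2] \quad\text{in }\mathcal{T}.
\end{equation}

The class of $h_Y/h_R$ modulo $\ZZ[u^{\pm1}]$ defines an additive invariant of objects $Y\in\mathcal{T}$, and it is unaffected by $s$. We have $h_X/h_R = (1-u)^2/(1+7u+u^2)$, so \eqref{last} implies that $1+7u+u^2$ divides $1-(-1)^ju^{-i-1}$. The roots of $1+7u+u^2$ are not roots of unity, and so $i=-1$. Now \eqref{last} says that the minimal graded syzygies $\Omega^aX$ and $s^{-1}\Omega^{a-j+2}X$ are isomorphic for $a\gg0$. The least degree of a generator of $\Omega^aX$ increases strictly with $a$, and so $j=2$. Hence $sX\cong X$ in $\mathcal{T}$, which contradicts \eqref{points}.
\end{proof}

\end{document}
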